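\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\e}{\epsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\bA}{\mathbf A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fm}{\mathfrak m}
\newcommand{\tu}{\widetilde u}
\newcommand{\tp}{\widetilde\phi}
\newcommand{\pv}{\mathrm{p.v.}\!}
\newcommand{\rex}{\rho_{\mathrm{ext}}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[NLS approximation for the Vlasov-Poisson system]
{The NLS approximation and nonlinear Landau damping for the ion Vlasov-Poisson system}
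\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study modulated ion-acoustic wave packets of amplitude $\e$ in the one-dimensional Vlasov-Poisson system, on times of order $\e^{-2}$, near a compactly supported equilibrium of fixed positive temperature. If the group velocity exceeds all ion velocities, we justify the cubic nonlinear Schr\"odinger (NLS) approximation for smooth envelopes of any size. Otherwise some ions travel with the packet, which is the regime of nonlinear Landau damping. There we prove, for small analytic envelopes, that the limit is a Schr\"odinger equation coupled to a continuum of Burgers equations. We also prove that no nonlocal NLS equation of the form proposed by Ichikawa and Taniuti in 1973 describes this limit. The main difficulties are a continuum of resonances and a critical layer. They are treated by a level curve formulation, a normal form combined with space-time estimates, and a convergent expansion of the layer.
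\end{abstract}
\maketitle

\section{\textbf{Introduction}}

The nonlinear Schr\"odinger (NLS) equation is the standard model for the envelope of a weakly nonlinear wave packet in a plasma. Its rigorous theory has been developed for fluid models. A collisionless plasma, however, obeys a kinetic equation, and its particles can resonate with the packet. In this paper we consider the ion Vlasov-Poisson system
\begin{equation}\label{VP}
\partial_tf+v\partial_xf-\partial_x\phi\,\partial_vf=0,\qquad
\partial_x^2\phi=e^\phi-\int_\R f\,dv-\rex ,
\end{equation}
where $x,v\in\R$, $f$ is the ion distribution and $\phi$ is the potential. The given charge $\rex$ represents an antenna which launches the wave and is then switched off.

Let $\mu\in C_c^\infty(\R)$ be an even equilibrium with $\int\mu=1$, with support $[-v_*,v_*]$, and with $\mu'<0$ on $(0,v_*)$. Put
\[
d\nu=-\mu'(a)\,da,\qquad G(z)=\int\frac{d\nu}{z-a}=\int\frac{\mu(a)\,da}{(z-a)^2},\qquad D(k,z)=1+k^2-G(z).
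\]
We assume $G(v_*)=1+k_*^2$ with $k_*>0$. By Jensen's inequality this holds whenever $v_*\le1$. For $|k|\le k_*$ the equation $D(k,z)=0$ has a unique root $z=c(k)\ge v_*$, and $\omega(k)=kc(k)$ is the dispersion relation of undamped ion-acoustic waves. Fix $0<k_0<k_*$ and set $c=c(k_0)$, $\omega_0=\omega(k_0)$, $c_g=\omega'(k_0)$, $p=\omega''(k_0)/2$. We look for solutions with
\begin{equation}\label{ansatz}
\phi\approx\e\bA,\qquad \bA=A(T,X)e^{i\theta}+c.c.,\qquad \rex=\e^3\big(S(T,X)e^{i\theta}+c.c.\big),
\end{equation}
where $T=\e^2t$, $X=\e(x-c_gt)$ and $\theta=k_0x-\omega_0t$. With $b(a)=1/(c-a)$, $b_g=b(c_g)$ and $g_j=\int b^jd\nu$, define the real constants
\begin{gather*}
\kappa=-\mu'(c_g),\qquad d=1-\pv\int\frac{d\nu}{c_g-a},\qquad \alpha=-1-\frac{3g_2^2}{4k_0^2},\\
\beta_0=\frac{(g_3-1)^2}{6k_0^2}+\frac{g_5-1}2,\qquad
\beta=\beta_0+2b_g^2-b_g^4+\int\frac{(b^2-b_g^2)^2}{c_g-a}\,d\nu ,
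\end{gather*}
and let $\cL=(g_2/k_0)(i\partial_T+p\partial_X^2)$. The modulation system derived below is
\begin{equation}\label{SB}
\left\{\begin{aligned}
&\cL A=(\alpha\Psi+\beta|A|^2)A+S,\\
&\partial_TU+(w+U)\partial_XU+\partial_X\Psi=0,\\
&d\,\Psi=\alpha|A|^2+\kappa\ \pv\int_\R U\,dw .
\end{aligned}\right.
\end{equation}
Here $U(T,X,w)$ describes the ions of velocity $c_g+\e w$, and $\Psi(T,X)$ is the slow potential that they feel.

Two cases occur for every $\mu$ as above. For small $k_0$ we have $c_g>v_*$. Then $\kappa=0$, $d=1-G(c_g)<0$, and for $S=0$ the system reduces to the NLS equation
\begin{equation}\label{NLS}
\cL A=(\beta+\alpha^2/d)|A|^2A .
\end{equation}
For $k_0$ near $k_*$ we have $0<c_g<v_*$, so that $\kappa>0$. If the term $U\partial_XU$ is dropped, then $\pv\int U\,dw=\pi\cH\Psi$, where $\cH$ is the Hilbert transform. One then obtains, for $S=0$, an equation of the form
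\begin{equation}\label{IT}
\cL A=\big(q_1|A|^2+q_2\cH|A|^2\big)A,\qquad q_1,q_2\in\R .
\end{equation}
Equations of this form were derived formally for collisionless plasmas by Ichikawa and Taniuti \cite{IT}. They remain the usual model of nonlinear Landau damping of wave envelopes; see for example \cite{CM}.

Let us review the earlier work. The NLS approximation was justified for semilinear problems by Kalyakin \cite{K} and by Kirrmann, Schneider and Mielke \cite{KSM}. Resonances at the wave numbers $0$ and $k_0$ were treated by Schneider \cite{S}. Water waves were treated by Totz and Wu \cite{TW} and by D\"ull, Schneider and Wayne \cite{DSW}. For the ion Euler-Poisson system, the formal derivation goes back to Shimizu and Ichikawa \cite{SI}, and the approximation theorem is due to Liu and Pu \cite{LP}. That paper is our starting point. It has been extended to counter-propagating packets \cite{LLP} and to the non-isentropic system \cite{LP2}.

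On the kinetic side, Han-Kwan \cite{HK} derived the KdV equation from the ion Vlasov-Poisson system in a limit where the ions become cold. Nguyen \cite{N} analysed the undamped linear waves of compactly supported equilibria for electrons, and $k_*$ is the analogue of his survival threshold. We know of no earlier justification of an NLS approximation for the Vlasov-Poisson system, and of no rigorous result on the validity of \eqref{IT}.

Besides the difficulties of the fluid problem, namely quasilinear quadratic terms and resonances at $0$ and $k_0$, the kinetic problem has three new ones:
\begin{enumerate}
\item the linearized system has a continuum of free streaming modes;
\item these modes resonate with the carrier and a second wave, so no bounded normal form removes the quadratic terms;
\item if $c_g<v_*$, the ions within $\mathcal O(\e)$ of $c_g$ respond nonlinearly exactly on the time scale $\e^{-2}$.
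\end{enumerate}
Our main results are the following.

\begin{theorem}\label{T1}
Assume $c_g>v_*$. Let $T_0>0$ and let $A\in C(\R,H^\infty(\R))$ be any solution of \eqref{NLS}. There are $C,\e_0>0$ such that for $0<\e<\e_0$ the system \eqref{VP} with $\rex=0$ has a smooth solution on $[0,T_0/\e^2]$ with
\[
\sup_{t,x,v}\Big(|\phi-\e\bA|+\Big|f-\mu(v)+\e\frac{\mu'(v)}{c-v}\bA\Big|\Big)\le C\e^{3/2}.
\]
\end{theorem}

\begin{theorem}\label{T2}
Assume $c_g\le v_*$. Let $T_0,\sigma_0>0$, and let $\chi\in C_c^\infty((0,T_0))$ satisfy $\|\chi^{(j)}\|_{L^\infty}\le C^{j+1}(j!)^{5/4}$ for some $C$ and all $j$. There is $\delta_0>0$ such that the following holds for
\[
S=\chi(T)S_0(X),\qquad \|e^{\sigma_0|K|}\widehat S_0(K)\|_{L^2}\le\delta\le\delta_0 .
\]
The system \eqref{SB} has a solution $(A,\Psi,U)$ for $T\le T_0$ which vanishes for $T\le0$, is smooth in $T$ and is analytic in $X$. For all small $\e$, the system \eqref{VP} has a smooth solution on $[0,T_0/\e^2]$ with $f|_{t=0}=\mu$. It satisfies $f(t,x,a+u(t,x,a))=\mu(a)$ for $|a|\le v_*$, where
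\[
\sup_{t,x,a}\Big(|\phi-\e\bA|+\Big|u-\e b(a)\bA-\e U\Big(T,X,\frac{a-c_g}\e\Big)\Big|\Big)\le C\e^{3/2}.
\]
\end{theorem}

\begin{theorem}\label{T3}
Assume $c_g<v_*$. In Theorem \ref{T2} let $3|p|T_0\le1$, and let $\chi\ge0$ be nonzero and supported in $(0,T_0/2)$. Let $S_0$ be a small positive multiple of a fixed function whose Fourier transform is continuous, nonnegative, supported in $[-1,1]$ and positive at $0$. Then for every $q_1,q_2\in\R$ and every solution $A'\in C([T_0/2,T_0],H^2)$ of \eqref{IT},
\[
\liminf_{\e\to0}\ \e^{-1}\sup_{T_0/2\le\e^2t\le T_0}\big\|\phi-\e(A'e^{i\theta}+c.c.)\big\|_{L^\infty}>0 .
\]
\end{theorem}

\begin{remark}
The antenna is off during the time interval in Theorem \ref{T3}. Thus the error of \eqref{IT} for the unforced system is of the same order in $\e$ as the wave. Equation \eqref{IT} is correct to third order in $\delta$ and fails at the fifth. The missing term has the form of a plasma echo \cite{GOM}. Nonlinear layers of resonant particles are familiar in physics, for instance from the single wave model \cite{BMT}, but we have not found \eqref{SB} in the literature.
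\end{remark}

\begin{remark}
The constant $\delta_0$ does not depend on $\e$. Replacing $\e$ by $\lambda\e$ with $\lambda$ large shows that Theorem \ref{T2} covers pulses $\lambda^2\chi(\lambda^2T)S_0(X)$ with analytic $S_0$ of any size, for $T\le T_0/\lambda^2$. In the resonant case we do not treat Sobolev envelopes, nor times after the level curves overturn. Maxwellians are not covered, since they carry no undamped waves.
\end{remark}

In Section 2 we derive \eqref{SB} and construct approximate solutions with small residual. Section 3 contains the error equation and the plan of its analysis. Section 4 proves the linear estimate needed for Theorem \ref{T1}. Theorems \ref{T1} and \ref{T2} are proved in Section 5, and Theorem \ref{T3} in Section 6.

\textbf{Notation}. We write $h(X)=\int\widehat h(K)e^{iKX}dK$, and $\cH$ has symbol $-i\sgn K$. The constants in $\lesssim$ and $\mathcal O$ do not depend on $\e$. We put $E(\phi)=e^\phi-1-\phi$ and $\varrho(a)=-\mu'(a)/a$. The function $\varrho$ is smooth, even and nonnegative. Finally,
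\[
|r|_\nu^2=\int|r(a)|^2a\,d\nu,\qquad \tn r=\sup_a\|r(\cdot,a)\|_{H^2_x}.
\]
By the Cauchy-Schwarz inequality, $|\int hr\,d\nu|\le(\int|h|^2\varrho\,da)^{1/2}|r|_\nu$.

\section{\textbf{Derivation of the modulation equations and estimates for the residual}}

\subsection{Level curves}
Fix $a_*\in(v_*,c)$, with $a_*<c_g$ if $c_g>v_*$, and let $I=[-a_*,a_*]$. We describe $f$ by its level curves $v=a+u(t,x,a)$, $a\in I$. This is the classical water bag formulation; see \cite{Z,B}. It reads
\begin{equation}\label{WB}
\partial_tu+\partial_x\Big(au+\frac{u^2}2+\phi\Big)=0,\qquad
(1-\partial_x^2)\phi+E(\phi)=\int u\,d\nu+\rex .
\end{equation}
If its right side is small in $H^2$, the second equation has a unique small solution $\phi$, which is two derivatives smoother. So \eqref{WB} is a family of Burgers equations with a smoothing coupling. For smooth small $\rex$, the usual energy method gives a local solution with $u(t_0)=0$ and values in $C(I,H^s)$ for all $s$. It continues as long as $\tn u$ stays small.

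Given such a solution, transport $\mu$ from time $t_0$ by the flow $\dot x=v$, $\dot v=-\partial_x\phi$, and call the result $f$. The line $v=a$ is carried to the graph of $a+u$, so these graphs are ordered and $f(t,x,a+u)=\mu(a)$. Hence $\int f\,dv=\int\mu(a)\,d_a(a+u)=1+\int u\,d\nu$, and $(f,\phi)$ solves \eqref{VP}. It therefore suffices to study \eqref{WB}.

\subsection{The dielectric function}
Let $G_h(z)=\int h\,d\nu/(z-a)$ and $M(z)^2=\int\varrho\,|z-a|^{-2}da$. Let $\Sigma=\{(k,\pm\omega(k)):|k|\le k_*\}$.

\begin{lemma}\label{LD}
For $\im z\ne0$ the following hold.

(a) $|G_h(z)|\lesssim\|h\|_{C^1(I)}$, also if an interval centred at $\re z$ is removed from the integral. For smooth $h$, $G_h$ is Lipschitz in each half plane, and $G_h(c_g\pm i0)=P[h]\mp i\pi\kappa h(c_g)$, where $P[h]=\pv\int h\,d\nu/(c_g-a)$.

(b) $|D(k,z)|\gtrsim\min(1,|\im z|)$. The boundary values of $D$ on the real axis vanish only for $|k|\le k_*$ and $z=\pm c(k)$.

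(c) $M^2\lesssim|\im z|^{-1}$ and $M^2\lesssim1+k^2+|D|/|\im z|$.

(d) $0<c_g<c<c(0)$ and $b_g=g_2/(2k_0^2)$. If three points of $\Sigma$ have sum zero, then one of them is $(0,0)$.
\end{lemma}

\begin{proof}
Part (a) is the standard bound for Cauchy integrals, obtained by subtracting the value of $h\mu'$ at $\re z$, together with the Plemelj formula.

Since $d\nu=a\varrho\,da$ and $\int a\varrho\,da=0$,
\[
zD=z(1+k^2)-\int\frac{a^2\varrho\,da}{z-a},\qquad
\frac Dz=\frac{1+k^2+\int\varrho}z-\int\frac{\varrho\,da}{z-a}.
\]
The imaginary part of the first identity gives $|zD|\ge|\im z|$. As $G(\infty)=0$, the bound in (b) follows. On the real axis, $\im G\ne0$ for $0<|z|<v_*$, and $G(0)=-\int\varrho<0$. For $|z|\ge v_*$, $G$ is even and decreasing in $|z|$. This proves (b).

The first bound in (c) is clear. It implies the second for small $|z|$, where $|D|\ge1$. For the other $z$, take the imaginary part of the second identity.

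For $0\le k\le k_*$ we have $c'(k)=2k/G'(c(k))$. With $z=c(k)$, the evenness of $\mu$ gives
\[
-\tfrac12zG'(z)=G(z)+\int\frac{a\mu\,da}{(z-a)^3}\ge1+k^2 .
\]
Hence $c(k)$ is strictly decreasing and $\omega'=c(k)+kc'(k)>0$. Also $c-c_g=2k_0^2/g_2$. Consequently, for $k_1,k_2>0$ with $k_1+k_2\le k_*$,
\[
|\omega(k_1)-\omega(k_2)|<\omega(k_1+k_2)<\omega(k_1)+\omega(k_2).
\]
This proves (d).
\end{proof}

The formula $c_g=c-2k_0^2/g_2$ also confirms that $c_g>v_*$ for small $k_0$ and $c_g<v_*$ for $k_0$ near $k_*$.

\subsection{Formal derivation}
We use real profiles $h=\sum_mh_m(T,X)e^{im\theta}$. On the mode $e^{i(m\theta+KX-\Omega T)}$ we have $\partial_x=ik$ and $\partial_t=-i\tau$, where
\begin{equation}\label{freq}
k=mk_0+\e K,\qquad \tau=m\omega_0+\e c_gK+\e^2\Omega .
\end{equation}
Let $z=\tau/k$, and let $B$ and $D$ denote the multipliers $1/(z-a)$ and $D(k,z)$. The first equation of \eqref{WB} is $u=B(\phi+u^2/2)$. Put
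\begin{equation}\label{prof}
\tp=\e\bA+\e^2\Phi,\qquad \tu=\e y+\e^2Y,\qquad y=B\bA,\qquad Q=\tfrac12(y+\e Y)^2,
\end{equation}
with $\Phi_{\pm1}=0$. Then \eqref{WB} becomes
\begin{equation}\label{P}
\left\{\begin{aligned}
Y&=B(\Phi+Q),\\
D\Phi_m&=\Big(\int BQ\,d\nu-\e^{-2}E(\tp)\Big)_m\qquad(m\ne\pm1),\\
\e^{-2}DA&=\e^{-1}\Big(\int BQ\,d\nu-\e^{-2}E(\tp)\Big)_1+S .
\end{aligned}\right.
\end{equation}
For $m\ne0$ we have $B=b+\mathcal O(\e)$. For $|m|\ge2$ we have $D=(m^2-1)k_0^2+\mathcal O(\e)$. For $m=1$ we have $D=G(c(k))-G(z)$, and so $\e^{-2}D=\cL+\mathcal O(\e)$. Moreover
\[
\e^{-2}E(\tp)=\tfrac12\bA^2+\e\big(\bA\Phi+\tfrac16\bA^3\big)+\mathcal O(\e^2).
\]
To leading order the second harmonic and the mean therefore satisfy
\begin{equation}\label{lead}
\Phi_2=\frac{g_3-1}{6k_0^2}A^2,\qquad Y_2=b\Big(\Phi_2+\frac{b^2A^2}2\Big),\qquad \Phi_0+|A|^2=\int Y_0\,d\nu .
\end{equation}
The first harmonic satisfies
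\begin{equation}\label{lead1}
\begin{aligned}
\cL A-S&=\int b^2(AY_0+\bar AY_2)\,d\nu-A\Phi_0-\bar A\Phi_2-\tfrac12|A|^2A\\
&=A\Big(\int b^2Y_0\,d\nu-\Phi_0+\beta_0|A|^2\Big).
\end{aligned}
\end{equation}
For $m=0$ we have $z=c_g+\e\Omega/K$ and $\e B=B^0:=K/(\Omega-wK)$, where $w=(a-c_g)/\e$. Set $U=\e Y_0$ and $\Psi=\Phi_0+b_g^2|A|^2$. For bounded $w$ we get $U=B^0(\Psi+U^2/2)$, which is the second equation of \eqref{SB}. Adding the contributions of the layer and of the other ions gives
\begin{equation}\label{mom}
\int hY_0\,d\nu=P[h]\Phi_0+P[hb^2]|A|^2+\kappa h(c_g)\ \pv\int U\,dw .
\end{equation}
Since $(b^2-b_g^2)/(c_g-a)=-bb_g(b+b_g)$ and $g_1=1+k_0^2$, we have
\[
P[b^2]-1+db_g^2=-1-b_gg_2-b_g^2k_0^2=\alpha .
\]
Expanding the square in the definition of $\beta$ gives $\beta=\beta_0+P[b^4]-b_g^2(P[b^2]-1+\alpha)$. With these two identities, inserting \eqref{mom} for $h=1$ and $h=b^2$ into \eqref{lead} and \eqref{lead1} yields exactly \eqref{SB}.

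In the rest of this section we make this derivation quantitative. The residuals are
\[
\mathrm{Res}_1=\partial_t\tu+\partial_x\big(a\tu+\tfrac12\tu^2+\tp\big),\qquad
\mathrm{Res}_2=(1-\partial_x^2)\tp+E(\tp)-\int\tu\,d\nu-\rex .
\]

\subsection{The case $c_g>v_*$}
Take $A$ from Theorem \ref{T1} and multiply it by a smooth function of $T$ which vanishes for $T\le-1$ and equals $1$ for $T\ge0$. The product $A^0$ solves \eqref{NLS} with a forcing $S$ supported in $-1\le T\le0$. We use this $S$ in $\rex$.

Let $\cC$ be the space of functions in $H^\infty((-\infty,T_0+1)\times\R)$ which vanish for $T\le-1$. We use the same letter for trigonometric polynomials in $\theta$ with such coefficients, which may depend continuously on $a\in I$. A family is $\mathcal O(\e^j)$ in $\cC$ if its degree in $\theta$ is bounded and all its Sobolev norms are $\mathcal O(\e^j)$, uniformly in $a$.

\begin{lemma}\label{LA}
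For every $N\ge2$ there is an approximation \eqref{prof}, with envelope $A^\e$, such that
\[
A^\e-A^0=\mathcal O(\e^{1/2}),\qquad y-b\bA^\e=\mathcal O(\e),\qquad \Phi,Y=\mathcal O(1)\quad\text{in }\cC ,
\]
and $\tn{\mathrm{Res}_1}+\|\mathrm{Res}_2\|_{H^2}\lesssim\e^{N-1/2}$ for $t\le T_0/\e^2$.
\end{lemma}

\begin{proof}
For $m\ne0$ replace $B$ by its Taylor polynomial in $\e$ of degree $N$, which is a differential operator. Replace $D$ accordingly, and replace $E$ by its Taylor polynomial of degree $N+1$.

For $m=0$ we keep the exact symbols, with $\im\Omega\ge1$, and write $D=D_0+\e^2K^2$ with $D_0=1-G(z)$. If $z$ is near $c_g$, then $B$ and $D_0^{-1}$ are bounded, because $c_g\notin I$ and $d\ne0$. Otherwise $|\im z|=|z-c_g|\im\Omega/|\Omega|\gtrsim1/|\Omega|$. By Lemma \ref{LD}(b), $|B|+|D_0|^{-1}\lesssim|\Omega|$ in both cases. With $b_0=1/(c_g-a)$ we have $B-b_0=-\e(\Omega/K)Bb_0$, and hence
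\[
|K(B-b_0)|+|K(D_0^{-1}-d^{-1})|\lesssim\e|\Omega|^3 .
\]
These symbols are holomorphic in $\Omega$. So $B$ and $D_0^{-1}$ are causal operators, bounded on $\cC$ uniformly in $\e$. Let $e=(B-b_0)h$ or $e=(D_0^{-1}-d^{-1})h$, with $h=\mathcal O(1)$. Then $e=\mathcal O(1)$ and $\partial_Xe=\mathcal O(\e)$ in $\cC$. By interpolation, $e$ and all its derivatives are $\mathcal O(\e^{1/2})$ in $L^\infty$. Therefore
\begin{equation}\label{low}
h'e=\mathcal O(\e^{1/2})\quad\text{in }\cC\quad\text{whenever }h'=\mathcal O(1).
\end{equation}

Call an $\e$-dependent map \emph{regular} if it takes $\mathcal O(1)$ families to $\mathcal O(1)$ families, and takes $\mathcal O(\e^j)$ differences of such families to $\mathcal O(\e^j)$ differences. Products, derivatives, integrals in $a$ and the two operators above are regular. Define the regular map $\mathcal F(A)=(\Phi,Y)$ by the formulas \eqref{lead} for $m=\pm2$, by
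\[
\Phi_0=D_0^{-1}\Big(\int Bb^2|A|^2d\nu-|A|^2\Big),\qquad Y_0=B(\Phi_0+b^2|A|^2),
\]
and by zero for the other harmonics. Solve the second equation of \eqref{P} for the leading term in $\Phi_m$ and insert the result in the first. This gives
\begin{equation}\label{it1}
(\Phi,Y)=\mathcal F(A)+\e\mathcal F_1(A,\Phi,Y)
\end{equation}
with $\mathcal F_1$ regular. Since $y^2$ and $\bA^2$ have no first harmonic, the third equation of \eqref{P} is the first line of \eqref{lead1}, up to $\e$ times a regular map. Insert \eqref{it1} there. The mean terms are multiplied by $A$, so \eqref{low} allows us to replace $B$ and $D_0^{-1}$ by $b_0$ and $d^{-1}$. This produces \eqref{mom} with $\kappa=0$, and we obtain
\begin{equation}\label{it2}
\cL A-(\beta+\alpha^2/d)|A|^2A=S+\e^{1/2}\mathcal F_2(A,\Phi,Y)
\end{equation}
with $\mathcal F_2$ regular.

Start from $(A^0,\mathcal F(A^0))$ and iterate. At each step evaluate $\mathcal F_1,\mathcal F_2$ at the previous iterate, solve \eqref{it2} with zero data at $T=-1$, and then use \eqref{it1}. By Gronwall's inequality the solutions of \eqref{it2} exist up to $T_0+1$ for small $\e$, and a change $\mathcal O(\e^j)$ of the forcing changes them by $\mathcal O(\e^j)$. Each step thus gains a factor $\e^{1/2}$. After $2N$ steps \eqref{P} holds up to $\mathcal O(\e^N)$. The Taylor remainders are no larger. Passing from $X$ to $x$ costs $\e^{-1/2}$ in $L^2$.
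\end{proof}

\subsection{The case $c_g\le v_*$}
Now $c_g$ is interior to $I$. Let $\Lambda=(T_0+2)/\sigma_0$. We work with series
\[
h=\sum_{n\ge1}\sum_{|m|\le n}\int_\R\int_{|K|\le\Lambda n}\widehat h(n,m,K,\Omega)\,e^{i(m\theta+KX-(\Omega+in)T)}\,dK\,d\Omega .
\]
Products become convolutions in $(n,m,K,\Omega)$. Multipliers act with $\Omega+in$ in place of $\Omega$. The norms
\begin{align*}
\|h\|_1&=\sum_{n,m}\int e^{(T_0+1)n+|\Omega|^{3/4}}\big(\|\widehat h\|_{L^1_K}+\|\widehat h\|_{L^2_K}\big)d\Omega,\\
\|h\|_0&=\sum_{n,m}e^{T_0n}\|\widehat h\|_{L^1_{K,\Omega}}
\end{align*}
are submultiplicative, and $\|h\|_0$ bounds $\sup|h|$ for $T\le T_0$. If $h$ depends on $a$ or $w$, then $|\widehat h|$ is replaced by a norm in that variable. The weight $\ell=1+|\Omega|/n$ is also submultiplicative. For every $j$, using the Cauchy-Schwarz inequality in $K$ for the second bound,
\begin{equation}\label{10}
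\|(n+|\Omega|)^jh\|_0\lesssim\|h\|_1,\qquad
\big\|(n+|\Omega|)^j\min(1,\e/|K|)h\big\|_0\lesssim\e^{1/2}\|h\|_1 .
\end{equation}
Integration by parts gives $|\int\chi(T)e^{i(\Omega+in)T}dT|\lesssim\exp(-c_1|\Omega|^{4/5})$ with $c_1>0$, uniformly in $n\ge0$. We assign to the index $n$ the part of $S$ with $\Lambda(n-1)\le|K|<\Lambda n$. Then $S$ is a series with $\|S\|_1\lesssim\delta$. In this subsection the constants do not depend on $\delta$.

We first solve \eqref{SB}. The symbol $B^0=K/(\Omega+in-wK)$ satisfies
\begin{equation}\label{B0}
|B^0|\le\Lambda,\quad \int|B^0|^2dw\le\pi\Lambda,\quad |wB^0|\le2\ell,\quad \pv\int B^0dw=-i\pi\sgn K .
\end{equation}
Hence \eqref{SB} follows from
\begin{equation}\label{FP}
\begin{gathered}
A=\cL^{-1}\big((\alpha\Psi+\beta|A|^2)A+S\big),\qquad U=B^0\big(\Psi+\tfrac12U^2\big),\\
(d-\pi\kappa\cH)\Psi=\alpha|A|^2+\kappa\mathcal N,\qquad \mathcal N=\int B^0\tfrac12U^2\,dw .
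\end{gathered}
\end{equation}
The symbol of $d-\pi\kappa\cH$ is $D(0,c_g\pm i0)$, which is nonzero by Lemma \ref{LD}. The symbol of $\cL^{-1}$ is $\mathcal O(1/n)$. Measure $U$ in $L^2_w\cap L^\infty_w$ and eliminate $\Psi$. The right side for $(A,U)$ is then $\cL^{-1}S$ plus bounded multilinear terms of degree at least two. For small $\delta$ it is a contraction on a ball of radius $C\delta$, in each of the two norms.

Its fixed point is the solution in Theorem \ref{T2}. It is smooth in $T$ and analytic in $X$ because of the weight in $\|\cdot\|_1$. It vanishes for $T\le0$ because $\cL^{-1}$ and $B^0$ are Duhamel integrals from $T=-\infty$.

Next we solve a truncation of \eqref{P}. For a small fixed $\eta\in(0,1)$, let $\Pi$ be the projection onto
\[
\mathcal G=\{n\le\eta/\e,\ |\Omega|\le\eta/\e^2\}.
\]
Write $Y=Y^\circ+\e^{-1}U$, where $Y^\circ$ contains the harmonics $m\ne0$. Measure $Y^\circ$ in $C(I)$, and $U$ in the norm
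\[
\|U\|_{C(I)}+\e^{-1/2}\|U\|_{L^2(I)}+\e^{-1}\sup_{\|h\|_{C^1}\le1}\Big|\int hU\,d\nu\Big| .
\]

\begin{lemma}\label{LB}
For small $\eta$, $\delta$ and $\e$, the system \eqref{P}, with $\Pi$ applied to its right sides, has a real solution supported in $\mathcal G$ with
\[
\|\ell A^\e\|_1+\|\Phi\|_1+\|Y^\circ\|_1+\|U^\e\|_1\lesssim\delta .
\]
For $T\le T_0$ and uniformly in $a$, the approximation \eqref{prof} satisfies
\begin{gather}
\|(\tu,\tp)\|_{W^{3,\infty}}+\|\partial_t\tp\|_{L^\infty}+\e^{1/2}\|(\tu,\tp)\|_{H^3}\lesssim\e\delta e^T,\label{size}\\
\tn{\mathrm{Res}_1}+\|\mathrm{Res}_2\|_{H^2}\lesssim e^{-\eta/(2\e)}.\label{resB}
\end{gather}
\end{lemma}

\begin{proof}
\emph{The symbols on $\mathcal G$.} For $m\ne0$ we have $|z-c|\lesssim\eta$, so $B$ is bounded in $C^1(I)$. For $|m|\ge2$ we have $D=k^2-k_0^2+\mathcal O(\eta)$, so $D^{-1}$ is bounded.

For $m=\pm1$, $|D|$ is comparable to $|\tau-\omega(k)|$. Now $\e^{-2}(\tau-\omega(k))=\Omega+in+\mathcal O(K^2)$ with a real remainder, and $|K|\le\Lambda n$. Thus
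\begin{equation}\label{D1}
\e^{-2}|D|\gtrsim\max(n,|\Omega|-Cn^2)\gtrsim\ell .
\end{equation}

For $m=0$ we have $|\im z|=\e n/|K|\ge\e/\Lambda$. So $|\e B|\lesssim1$ and $\|\e B\|_{L^2(I)}\lesssim\e^{1/2}$. Since $|k|\le\Lambda\eta$, Lemma \ref{LD}(b) shows that $D^{-1}$ is bounded unless $z$ is near $\pm c(0)$. In that case $B$ is bounded, and $|\im z|=|z-c_g|\,n/|\Omega+in|\gtrsim1/\ell$. In all cases, therefore,
\begin{equation}\label{D0}
|D|^{-1}\lesssim\ell,\qquad |D|^{-1}\big(1+\|B\|_{C(I)}\big)\lesssim\e^{-1}.
\end{equation}

\emph{The fixed point.} Let the unknowns be supported in $\mathcal G$ and have size $\rho\ll1$ in the stated norms. Then $\ell y$ has size $\mathcal O(\rho)$ in $C^1(I)$. Write
\begin{equation}\label{Q}
Q=\tfrac12y^2+yU+\tfrac12U^2+\e R,\qquad R=Y^\circ(y+U)+\tfrac\e2(Y^\circ)^2,
\end{equation}
and $\e^{-2}E(\tp)=\frac12\bA^2+\e R'$. The terms $Q,R,R'$ are $\mathcal O(\rho^2)$ in $C(I)$, and $\frac12U^2+\e R$ is $\mathcal O(\e\rho^2)$ in $L^1(I)$. The harmonics are $0,\pm2$ in $y^2$ and $\bA^2$, $\pm1$ in $yU$, and $0$ in $U^2$. We compute the new $\Phi$ first, and use it in the equation for $Y$.

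The new $\Phi_m$ with $|m|\ge2$ is $\mathcal O(\rho^2)$. In $\Phi_0$, the terms $\int By^2d\nu$ and $\bA^2$ carry the weight $\ell$, by Lemma \ref{LD}(a). For them we use the first bound in \eqref{D0}. The remaining terms are $\mathcal O(\e\rho^2)$ in $L^1(I)$, and for them we use the second. So $\Phi$ is $\mathcal O(\rho^2)$, and then so is $Y^\circ$.

The new $U$ is $\Pi\e B(\Phi_0+Q_0)$. The first two parts of its norm are $\mathcal O(\rho^2)$ by the bounds on $\e B$. For the third part, use Lemma \ref{LD}(a) on $\Phi_0+\frac12(y^2)_0$, and use $|\e B|\lesssim1$ on $\frac12U^2+\e R_0$.

In the equation for $A$, the term $\e^{-1}\int B(yU)\,d\nu$ is $\mathcal O(\rho^2)$ by the third part of the norm of $U$. The other nonlinear terms are $\int BR_1d\nu$ and $R_1'$. By \eqref{D1}, the new $\ell A$ is $\mathcal O(\delta+\rho^2)$.

All these bounds are multilinear, so they hold for differences as well. The contraction principle with $\rho=C\delta$ gives the solution. The bound \eqref{size} follows from $|k|\lesssim n$ and $e^{nT}\le e^{T-T_0}e^{nT_0}$.

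\emph{The residual.} By construction,
\[
\mathrm{Res}_1=\e^2\partial_x(1-\Pi)Q,\qquad \mathrm{Res}_2=(1-\Pi)(E(\tp)-\rex).
\]
Outside $\mathcal G$ we have $n^3e^{-n-|\Omega|^{3/4}}\lesssim e^{-\eta/(2\e)}$. This gives \eqref{resB}.
\end{proof}

\begin{lemma}\label{LC}
Regard $U^\e$ as a function of $w=(a-c_g)/\e$, extended by zero for $a\notin I$. If $(A,U)$ solves \eqref{FP}, then $\|A^\e-A\|_0+\|U^\e-U\|_0\lesssim\e^{1/2}$, where $U^\e-U$ is measured in $L^2_w\cap L^\infty_w$.
\end{lemma}

\begin{proof}
Write $\simeq$ for equality up to $\mathcal O(\e^{1/2})$ in $\|\cdot\|_0$. By \eqref{10}, powers of $n+|\Omega|$ are harmless and $\Pi$ may be dropped. For $m\ne0$ we have $B=b+\mathcal O(\e(n+|\Omega|))$ in $C^1(I)$. The expansions of $D$ in Section 2.3 hold on $\mathcal G$ with similar remainders. Put $\Psi^\e=\Phi_0+b_g^2|A^\e|^2$, and let $\mathcal N^\e$ be formed from $U^\e$ as in \eqref{FP}.

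For $a\in I$ we have $U^\e\simeq B^0(\Phi_0+b^2|A^\e|^2+\frac12(U^\e)^2)$. By \eqref{B0}, $(b^2-b_g^2)B^0=\mathcal O(\e\ell)$ on this $w$-interval, whose length is $\mathcal O(1/\e)$. Outside it $|w|\gtrsim1/\e$, so there $B^0$ has norm $\mathcal O(\e^{1/2}\ell)$ in $L^2_w\cap L^\infty_w$. Hence
\[
U^\e\simeq B^0\big(\Psi^\e+\tfrac12(U^\e)^2\big).
\]

Next consider $\int hY_0\,d\nu$ for smooth $h$, with $Y_0=\Pi B(\Phi_0+Q_0)$ and $Q$ as in \eqref{Q}. The term $\e R$ contributes $\mathcal O(\e\|B\|_{L^2(I)})=\mathcal O(\e^{1/2})$. In the term $\frac12(U^\e)^2$ we use $B\,da=B^0dw$ and freeze $h\mu'$ at $c_g$. The error is $\mathcal O(\e\ell)$, by \eqref{B0}. For the remaining terms, Lemma \ref{LD}(a) gives
\[
G_h(z)=P[h]-i\pi\kappa h(c_g)\sgn K+\mathcal O\big((n+|\Omega|)\min(1,\e/|K|)\big),
\]
and likewise for $hb^2$. By \eqref{10}, we obtain \eqref{mom} with $\simeq$ in place of equality and with $\pi\cH\Psi^\e+\mathcal N^\e$ in place of $\pv\int U\,dw$.

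The relations \eqref{lead} and \eqref{lead1} hold with $\simeq$ as well. Indeed, the third part of the norm of $U^\e$ gives $\e^{-1}\int B(yU^\e)_1d\nu\simeq A^\e\int b^2Y_0\,d\nu$. The only term not accounted for in Section 2.3 is $\int BY_1^\circ U^\e d\nu$, and it is $\mathcal O(\|U^\e\|_{L^2(I)})=\mathcal O(\e^{1/2})$.

By the algebra following \eqref{mom}, $(A^\e,\Psi^\e,U^\e)$ satisfies \eqref{FP} up to $\simeq$. Since \eqref{FP} is a contraction in $\|\cdot\|_0$, the lemma follows.
\end{proof}

\section{\textbf{The basic ideas}}

Let $(u,\phi)$ solve \eqref{WB}. Put $r=u-\tu$, $V=a+\tu$ and $L=e^{\tp}-\partial_x^2$. Then
\begin{equation}\label{lin}
\partial_tr+\partial_x(Vr)+\partial_x\psi=F,\qquad L\psi=\int r\,d\nu ,
\end{equation}
where the second equation defines $\psi$, and
\begin{equation}\label{F}
F=-r\partial_xr-\mathrm{Res}_1+\partial_xL^{-1}\big(\mathrm{Res}_2+e^{\tp}E(\phi-\tp)\big).
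\end{equation}
The residual is very small. So we may lose fixed powers of $\e$ in the estimate for the linear system \eqref{lin}, and the issue is its exponential growth rate.

Let $J(t,x,a)=1+\mathcal O(\e)$, put $\sigma=\partial_tJ+\partial_x(VJ)$, and define
\[
\cE=\frac12\iint\frac{r^2}J\,a\,d\nu\,dx+\frac12\int\big(e^{\tp}\psi^2+(\partial_x\psi)^2\big)dx .
\]
This is a version of the energy-Casimir functional \cite{HMRW}. It is equivalent to $\int|r|_\nu^2dx$, because $\|\psi\|_{H^2}^2\lesssim\int|r|_\nu^2dx$. We have
\[
(\partial_t+V\partial_x-\partial_xV)J^{-1}=-\sigma J^{-2},\qquad
\partial_t(L\psi)=\int\big(F-\partial_x(Vr)\big)d\nu ,
\]
the latter because $\int d\nu=0$. Integration by parts now gives
\begin{equation}\label{en}
\begin{aligned}
\frac{d\cE}{dt}={}&-\frac12\iint\frac{\sigma r^2}{J^2}\,a\,d\nu\,dx+\iint\Big(V-\frac aJ\Big)r\,\partial_x\psi\,d\nu\,dx\\
&-\frac12\int e^{\tp}\partial_t\tp\,\psi^2dx+\iint\Big(\frac{ar}J+\psi\Big)F\,d\nu\,dx .
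\end{aligned}
\end{equation}

With $J=1$ the growth rate is the amplitude of the wave. In the setting of Theorem \ref{T2} this gives a factor $e^{C\delta/\e}$, which is beaten by \eqref{resB}. The use of analyticity to overcome resonances is known from work on model problems \cite{DHSZ}.

For Theorem \ref{T1} the rate must be $\mathcal O(\e^2)$. As in \cite{LP}, we build a correction into the energy: a suitable $J$ makes the first term in \eqref{en} of order $\e^2$. The next two terms remain of order $\e$. They cannot be removed in the same way, since $\omega_0\pm\omega(k)=a(k_0+k)$ has solutions with $|a|<v_*$. However, they involve only $\psi$ and one velocity moment of $r$. In space-time frequency these two quantities are small away from $\Sigma$, and the carrier does not shift $\Sigma$ onto itself except at two trivial points. We exploit this with a weight in the spirit of Bourgain's spaces \cite{Bo}, and with the velocity averaging argument of \cite{GLPS} at high frequency.

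\section{\textbf{The normal form transformation and the space-time estimate}}

In this section $c_g>v_*$, $(\tu,\tp)$ is given by Lemma \ref{LA}, and $t_0=-\e^{-2}$. We write $A$ for $A^\e$. We multiply $A,\tu,\tp$ by a smooth function of $T$ which equals $1$ for $T\le T_0$ and vanishes for $T\ge T_0+\frac12$. Put
\[
\bA^\sharp=(ik_0)^{-1}Ae^{i\theta}+c.c.,\qquad J=1+\e b^2\bA .
\]
Up to $\mathcal O(\e)$ we have $\partial_x\bA^\sharp=\bA$, $\partial_t\bA^\sharp=-c\bA$ and $\partial_t\bA=-c\partial_x\bA=ck_0^2\bA^\sharp$. Since $(c-a)b^2=b$, it follows that
\begin{equation}\label{J}
\sigma=\mathcal O(\e^2)\ \text{ in }W^{2,\infty},\qquad V-a/J=\e cb^2\bA+\mathcal O(\e^2).
\end{equation}

\begin{proposition}\label{Plin}
If $t_2\le T_0/\e^2$ and $r$ is a smooth solution of \eqref{lin} on $[t_0,t_2]$ with $r(t_0)=0$, then
\[
\|\psi\|_{L^2(t_0,t_2;H^1)}\lesssim\e^{-5}\sup_{t,a}\|F\|_{L^2}.
\]
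\end{proposition}

Let $\gamma=\Gamma\e^2$, where $\Gamma\ge1$ will be large. Until $\Gamma$ is fixed, all constants are independent of $\Gamma$, provided $\e\le\e_0(\Gamma)$. In this section $\widehat h(k,\tau)$ denotes the space-time Fourier transform of $e^{-\gamma t}h$, with respect to $e^{i(kx-\tau t)}$. Put $z=(\tau+i\gamma)/k$ and $D=D(k,z)$. For a large fixed $k_1$ define
\[
\vartheta(k,\tau)=1+|D|^{-1}\quad(|k|\le k_1),\qquad \vartheta(k,\tau)=\gamma^{-1/2}\quad(|k|>k_1).
\]
This weight is even, and $1\le\vartheta\lesssim\gamma^{-1}$ by Lemma \ref{LD}(b).

\begin{lemma}\label{Lw}
We have $\|\vartheta^{1/2}\widehat{\bA h}\|_{L^2}+\|\vartheta^{1/2}\widehat{\bA^\sharp h}\|_{L^2}\lesssim\gamma^{-1/2}\|\vartheta^{-1/2}\widehat h\|_{L^2}$.
\end{lemma}

\begin{proof}
Write $A$ as a superposition of the modes $e^{i(KX-\Omega T)}$. Its Fourier transform is integrable against any polynomial weight, uniformly in $\e$. By Minkowski's inequality and the evenness of $\vartheta$, it suffices to prove
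\begin{equation}\label{ww}
\vartheta(\zeta)\vartheta(\zeta')\lesssim\gamma^{-1}(1+|K|+|\Omega|)^2
\end{equation}
for $\zeta=(k,\tau)$ and $\zeta'=(k',\tau')$ with $\zeta-\zeta'=(k_0+\e K,\ \omega_0+\e c_gK+\e^2\Omega)$.

Let $\eta_1>0$ be small and fixed. If $\e|K|+\e^2|\Omega|\ge\eta_1$, then \eqref{ww} follows from $\vartheta\lesssim\gamma^{-1}\le\e^{-2}$. Assume the contrary. If $|k|$ or $|k'|$ exceeds $k_1$, then both exceed $k_1-k_0-1$. There $|D|\ge1$, since $G$ is bounded. Both weights are then $\mathcal O(\gamma^{-1/2})$.

Let now $|k|,|k'|\le k_1$. By Lemma \ref{LD}(b) and compactness, $\vartheta$ is bounded at distance at least $\eta_1$ from $\Sigma$. So we may assume that both points are within $\eta_1$ of $\Sigma$. By Lemma \ref{LD}(d) and compactness, $(\zeta,\zeta')$ is then close to $((k_0,\omega_0),0)$ or to $(0,-(k_0,\omega_0))$. By evenness we need only consider the first case. Since $G'(c)\ne0$,
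\[
\vartheta(\zeta)\lesssim\big(\gamma+|\tau-\omega(k)|\big)^{-1}.
\]
The weight $\vartheta(\zeta')$ is bounded unless $(\tau'+i\gamma)/k'$ is close to $\pm c(0)$. In the latter case $\vartheta(\zeta')\lesssim|k'|/\gamma$, and $|k'|\lesssim|\tau'-c_gk'|$ because $0<c_g<c(0)$. Taylor's formula at $k_0$ gives
\[
\tau-\omega(k)=\tau'-c_gk'+\mathcal O\big(k'^2+\e^2K^2+\e^2|\Omega|\big).
\]
Absorbing $k'^2$, we get $|k'|\lesssim(\gamma+|\tau-\omega(k)|)(1+K^2+|\Omega|)$. This proves \eqref{ww}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Plin}]
Extend $F$ by zero, and extend $r$ as the solution of \eqref{lin} for all $t$, with $r=0$ for $t\le t_0$. Let $\|r\|_\gamma^2=\iint e^{-2\gamma t}|r|_\nu^2\,dx\,dt$. This is finite, since $\cE$ is constant for large $t$. Put
\[
\mathcal R=\|r\|_\gamma+\e^{-4}\|F\|_\gamma,\qquad \fm=\int b^2r\,d\nu,\qquad
\mathcal M=\big\|\vartheta^{-1/2}(\widehat\psi,k\widehat\psi,\widehat\fm)\big\|_{L^2}.
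\]
The letter $\fr$ denotes any nonnegative function of $(k,\tau)$ with $\|\fr\|_{L^2}\lesssim\mathcal R$.

\emph{Step 1. The energy.} By \eqref{J}, the terms of order $\e$ in \eqref{en} are
\[
\e c\int\big(\bA\,\fm\,\partial_x\psi-\tfrac12k_0^2\bA^\sharp\psi^2\big)dx .
\]
Multiply \eqref{en} by $e^{-2\gamma t}$ and integrate in $t$. Plancherel's theorem and Lemma \ref{Lw} give
\begin{equation}\label{s1}
\gamma\|r\|_\gamma^2\lesssim\e^2\mathcal R^2+\e\gamma^{-1/2}\mathcal M^2=\e^2\mathcal R^2+\Gamma^{-1/2}\mathcal M^2 .
\end{equation}

\emph{Step 2. Frequencies $|k|>k_1$.} By \eqref{lin},
\[
\widehat r=\frac{\widehat\psi+\widehat{\tu r}}{z-a}+\mathcal O\big(\gamma^{-1}|\widehat F|\big).
\]
Let $h\in\{1,b^2\}$ and split $\int h\widehat r\,d\nu$ at $|a-\re z|=\e$. The inner part is $\mathcal O(\e^{1/2}|\widehat r|_\nu)$. In the outer part we use the formula above. There the coefficient of $\widehat\psi$ is bounded, by Lemma \ref{LD}(a), and $1/(z-a)$ has $L^2$ norm $\mathcal O(\e^{-1/2})$. Since $\tu=\mathcal O(\e)$, we get $|\int h\widehat r\,d\nu|\lesssim|\widehat\psi|+\e^{1/2}\fr$.

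The Poisson equation gives $(1+k^2)|\widehat\psi|\le|\int\widehat r\,d\nu|+\e\fr$. So for large $k_1$ we have $(1+k^2)|\widehat\psi|+|\widehat\fm|\lesssim\e^{1/2}\fr$. These frequencies therefore contribute $\mathcal O(\Gamma^{1/4}\e\mathcal R)$ to $\mathcal M$.

\emph{Step 3. Frequencies $|k|\le k_1$.} We use the normal form transformation
\[
r'=r+\partial_x(\xi r),\qquad \xi=-\e b^2\bA^\sharp .
\]
Since $(\partial_t+a\partial_x)\xi=\tu+\mathcal O(\e^2)$, the term $\partial_x(\tu r)$ cancels, and
\[
(\partial_t+a\partial_x)r'=-\partial_x(\psi+\xi\partial_x\psi)+\partial_xh_1+\partial_x^2h_2+F+\partial_x(\xi F).
\]
Here $h_1=((\partial_t+a\partial_x)\xi-\tu+\tu\partial_x\xi)r$ and $h_2=-\xi\tu r$ are both $\mathcal O(\e^2|r|)$. Solve for $\widehat{r'}$ and integrate against $h\,d\nu$, with $h\in\{1,b^2\}$. This gives
\begin{equation}\label{hm}
\begin{aligned}
\int h\widehat r\,d\nu={}&G_h(z)\widehat\psi-\e G_{hb^2}(z)\widehat{\bA^\sharp\partial_x\psi}
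+i\e k\Big(\bA^\sharp\int hb^2r\,d\nu\Big)^{\!\wedge}\\
&+\mathcal O\big((1+M(z))\e^2\fr\big).
\end{aligned}
\end{equation}
Take $h=1$ and use $L=1-\partial_x^2+\e\bA+\mathcal O(\e^2)$. Then
\[
|D\widehat\psi|\lesssim\e\mathfrak s+(1+M)\e^2\fr,\qquad
\mathfrak s=|\widehat{\bA\psi}|+|\widehat{\bA^\sharp\partial_x\psi}|+|\widehat{\bA^\sharp\fm}| .
\]
By Lemma \ref{LD}(b) and (c), we have $M^2\lesssim\gamma^{-1}$ and $(1+M^2)/|D|\lesssim\gamma^{-1}$. Also $\vartheta^{-1/2}|D|^{-1}\le|D|^{-1/2}\le\vartheta^{1/2}$. Hence
\[
\vartheta^{-1/2}|\widehat\psi|\lesssim\e\vartheta^{1/2}\mathfrak s+\e^2\gamma^{-1/2}\fr\le\e\vartheta^{1/2}\mathfrak s+\e\fr .
\]
Taking $h=b^2$ in \eqref{hm} gives $|\widehat\fm|\lesssim|\widehat\psi|+\e\fr$. By Lemma \ref{Lw}, these frequencies contribute $\mathcal O(\Gamma^{-1/2}\mathcal M+\e\mathcal R)$ to $\mathcal M$.

\emph{Step 4. Conclusion.} For large $\Gamma$, Steps 2 and 3 give $\mathcal M\lesssim\Gamma^{1/4}\e\mathcal R$. Then \eqref{s1} yields $\Gamma\|r\|_\gamma^2\lesssim\mathcal R^2$. We now fix $\Gamma$ large and obtain $\|r\|_\gamma\lesssim\e^{-4}\|F\|_\gamma$. The weight $e^{-\gamma t}$ is bounded above and below on $[t_0,t_2]$, an interval of length $\mathcal O(\e^{-2})$. The proposition follows.
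\end{proof}

\section{\textbf{The error estimates}}

The following lemma closes the nonlinear argument in both cases. It uses the smoothing by the Poisson equation to recover the derivative lost in $F$.

\begin{lemma}\label{LN}
Let $t_1-t_0\le\e^{-4}$, with $\rex=0$ for $t\le t_0$. Assume that, uniformly in $(t,a)$, the functions $\tu$, $\tp$, $J-1$ are $\mathcal O(\e)$ in $W^{3,\infty}$ and $\tu,\tp$ are $\mathcal O(\e^{1/2})$ in $H^3$. Put
\[
\varpi=\tn{\tu(t_0)}+\sup_t\big(\tn{\mathrm{Res}_1}+\|\mathrm{Res}_2\|_{H^2}\big),\qquad
\Theta_1=\int_{t_0}^{t_1}\sup_a\|\sigma\|_{W^{2,\infty}}dt .
\]
Assume that, for some $\Theta_2\ge1$ and all $t_2\le t_1$, smooth solutions of \eqref{lin} with $r(t_0)=-\tu(t_0)$ satisfy
\[
\|\psi\|_{L^2(t_0,t_2;H^1)}\le\Theta_2\Big(\varpi+\sup_{t\le t_2,\,a}\|F\|_{L^2}\Big).
\]
Let $\Theta=C\e^{-12}\Theta_2e^{C\Theta_1}$ with a sufficiently large constant $C$. If $4\Theta^2\varpi<1$, then the solution of \eqref{WB} with $u(t_0)=0$ exists on $[t_0,t_1]$, and
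\[
\tn{u-\tu}+\|\phi-\tp\|_{H^2}\lesssim\Theta\varpi .
\]
\end{lemma}

\begin{proof}
Suppose that the solution exists on $[t_0,t_2]$ and that $\Delta=\sup_{t\le t_2}\tn r$ is small. The Poisson equation gives $\|\phi-\tp\|_{H^2}\lesssim\Delta+\varpi$. So by \eqref{F},
\[
\|F\|_{H^1}+\|F+r\partial_xr\|_{H^2}\lesssim\varpi+\Delta^2 .
\]
For fixed $a$ let $\mathcal D=\partial_t+V\partial_x$ and $r_j=(J^{-1}\partial_x)^j(r/J)$. We have
\begin{gather*}
\mathcal Dr_0=J^{-1}(F-\partial_x\psi-\sigma r_0),\qquad [\mathcal D,J^{-1}\partial_x]=-\sigma J^{-2}\partial_x,\\
\frac d{dt}\int Jr_j^2\,dx=\int\big(\sigma r_j^2+2Jr_j\mathcal Dr_j\big)dx .
\end{gather*}
The quantity $e_j=(\sum_{i\le j}\int Jr_i^2dx)^{1/2}$ is equivalent to $\|r\|_{H^j}$. For $j=0,1,2$ these identities give
\[
\frac{de_j}{dt}\lesssim\|\sigma\|_{W^{2,\infty}}e_j+\|\psi\|_{H^{j+1}}+\varpi+\Delta^2 .
\]
For $j=2$ we have integrated by parts in the top order term coming from $r\partial_xr$. Moreover $\|\psi\|_{H^{j+2}}\lesssim\sup_a\|r\|_{H^j}$.

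Apply Gronwall's inequality for $j=0$, using the hypothesis on $\psi$, and then for $j=1$ and $j=2$. Each step costs at most a factor $C\e^{-4}e^{C\Theta_1}$. We obtain $\Delta\le\Theta(\varpi+\Delta^2)$. Since $\tn{r(t_0)}\le\varpi$ and $4\Theta^2\varpi<1$, continuity in $t_2$ gives $\Delta\le2\Theta\varpi$. So $\tn u$ stays small, and the solution continues up to $t_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Use Lemma \ref{LA} with $N=40$, and take $t_0=-\e^{-2}$, $t_1=T_0/\e^2$, and $J$ as in Section 4. Then $\tu(t_0)=0$ and $\varpi\lesssim\e^{39}$. By \eqref{J}, $\Theta_1\lesssim1$. By Proposition \ref{Plin} we may take $\Theta_2=C\e^{-5}$. So $\Theta\lesssim\e^{-17}$, and Lemma \ref{LN} applies.

For $t\ge0$ we have $\rex=0$ and $A^0=A$. Thus $\phi=\e\bA+\mathcal O(\e^{3/2})$ and $u=\e b\bA+\mathcal O(\e^{3/2})$ uniformly. On the level curve $v=a+u$,
\[
f=\mu(v-u)=\mu(v)-\e\mu'(v)b(v)\bA+\mathcal O(\e^{3/2}).
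\]
Outside the region covered by these curves, both $f$ and $\mu$ vanish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
The solution of \eqref{SB} was constructed in Section 2.5. Use the approximation of Lemma \ref{LB}, with $J=1$, $t_0=-\e^{-3}$ and $t_1=T_0/\e^2$. The exact solution is zero for $t\le0$. At $t_0$ we have $T=-1/\e$, so \eqref{size} and \eqref{resB} give $\varpi\lesssim e^{-\eta/(2\e)}$.

Since $\sigma=\partial_x\tu$, the bound \eqref{size} gives $\Theta_1\lesssim\delta/\e$. By \eqref{en} and \eqref{size},
\[
\frac{d\cE}{dt}\lesssim\e\delta e^{\e^2t}\cE+\cE^{1/2}\sup_a\|F\|_{L^2}.
\]
So we may take $\Theta_2=C\e^{-5}e^{C\delta/\e}$. Therefore $\Theta\lesssim\e^{-17}e^{C_1\delta/\e}$, with $C_1$ independent of $\delta$. Choose $\delta_0\le\eta/(8C_1)$. Then Lemma \ref{LN} applies for small $\e$, and the differences $u-\tu$ and $\phi-\tp$ are exponentially small. Finally,
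\[
\tp=\e\bA^\e+\mathcal O(\e^2),\qquad \tu=\e b\bA^\e+\e U^\e+\mathcal O(\e^2),
\]
and Lemma \ref{LC} completes the proof.
\end{proof}

\section{\textbf{Failure of the nonlocal NLS approximation}}

We prove Theorem \ref{T3}. Here $\kappa>0$. Write $S_0=\delta S_1$ with $S_1$ fixed. We claim that for small $\delta$ the envelope $A$ does not satisfy \eqref{IT} at $T=T_0$, for any $q_1,q_2$. The theorem follows from this claim and Theorem \ref{T2}. Indeed, $A-A'$ is then continuous and not identically zero, and $\theta$ runs through a period while $X$ changes by $\mathcal O(\e)$.

From \eqref{FP} we get, in the norm $\|\cdot\|_1$,
\[
A=\delta A^{(1)}+\mathcal O(\delta^3),\qquad \Psi=\delta^2\Psi^{(2)}+\mathcal O(\delta^4),\qquad \mathcal N=\delta^4\mathcal N^{(4)}+\mathcal O(\delta^6).
\]
Here $A^{(1)}=\cL^{-1}(\chi S_1)$ and, with $Z=|A^{(1)}|^2$,
\[
\Psi^{(2)}=\alpha(d-\pi\kappa\cH)^{-1}Z,\qquad \mathcal N^{(4)}=\frac12\int B^0\big(B^0\Psi^{(2)}\big)^2dw .
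\]

We compute $\mathcal N^{(4)}$. Let the two factors have frequencies $(K_j,\Omega_j)$ with $\im\Omega_j>0$, and let $K=K_1+K_2>0$. Put $w_j=\Omega_j/K_j$ and $w_0=(\Omega_1+\Omega_2)/K$. The kernel is
\[
\int_\R\frac{dw}{(w_0-w)(w_1-w)(w_2-w)} .
\]
It vanishes if $K_1,K_2>0$, since all poles then lie in the upper half plane. If $K_2<0$, we take the residue at $w_2$ and use $w_2-w_0=K_1(w_2-w_1)/K$. The kernel equals
\[
\frac{2\pi iK}{K_1(w_1-w_2)^2}=-\frac{2\pi iK}{K_1}\int_0^\infty s\,e^{is(\Omega_1/K_1+\Omega_2/|K_2|)}ds .
\]
The exponential represents two time delays. From now on hats denote the Fourier transform in $X$. For $K>0$, and with $K_2=K-K_1$, we obtain
\begin{equation}\label{echo}
\begin{aligned}
\widehat{\mathcal N}^{(4)}(T,K)=\frac{-2\pi i\alpha^2}{d^2+\pi^2\kappa^2}\int_K^\infty\frac K{K_1}\int_0^\infty
&s\,\widehat Z\Big(T-\frac s{K_1},K_1\Big)\\
&\times\widehat Z\Big(T-\frac s{|K_2|},K_2\Big)ds\,dK_1 .
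\end{aligned}
\end{equation}
The function $\widehat Z$ is continuous and bounded, and it vanishes for $T\le0$ and for $|K|\ge2$. Hence $\widehat{\mathcal N}^{(4)}(T_0,K)$ is continuous for $K>0$ and tends to $0$ as $K\downarrow0$.

On the other hand,
\[
i\widehat A^{(1)}(T,K)=\frac{k_0}{g_2}\widehat S_1(K)\int_0^Te^{-ipK^2(T-T')}\chi(T')\,dT' .
\]
Where this is nonzero, its argument lies in $[-|p|T_0,|p|T_0]$. It is nonzero for small $|K|$ and $T\ge T_0/2$. So the argument of the integrand in \eqref{echo} is at most $4|p|T_0<\pi/2$ in modulus, and for $T=T_0$ and small $K>0$ the integrand does not vanish identically. As $\alpha\ne0$, we conclude that $\mathcal N^{(4)}(T_0,\cdot)\ne0$.

Suppose now that the claim fails along a sequence $\delta\to0$. The function $A(T_0,\cdot)$ is analytic and not identically zero. Comparing \eqref{SB} with \eqref{IT} gives
\[
\alpha\Psi+\beta|A|^2=(q_1+q_2\cH)|A|^2\quad\text{at }T=T_0 .
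\]
Insert this in the equation for $\Psi$ in \eqref{FP}. Since $\alpha\kappa\ne0$, there are constants $\lambda_\delta\in\mathbb C$ with $\widehat{\mathcal N}=\lambda_\delta\widehat{|A|^2}$ for $K>0$ at $T=T_0$. Divide by $\delta^4$ and pass to the limit in $L^2(0,\infty)$. We find
\[
\widehat{\mathcal N}^{(4)}(T_0,K)=\lambda\widehat Z(T_0,K),\qquad K>0,
\]
for some $\lambda\in\mathbb C$. As $K\downarrow0$ the left side tends to zero, while $\widehat Z(T_0,0)>0$. So $\lambda=0$. The real function $\mathcal N^{(4)}(T_0,\cdot)$ then vanishes, which is a contradiction. This proves Theorem \ref{T3}. \qed

\begin{thebibliography}{99}
\bibitem{BMT} N. J. Balmforth, P. J. Morrison and J.-L. Thiffeault, Pattern formation in Hamiltonian systems with continuous spectra; a normal-form single-wave model, arXiv:1303.0065.
\bibitem{B} N. Besse, On the waterbag continuum, Arch. Ration. Mech. Anal. 199 (2011), 453--491.
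\bibitem{Bo} J. Bourgain, Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations, Geom. Funct. Anal. 3 (1993), 107--156, 209--262.
\bibitem{CM} D. Chatterjee and A. P. Misra, Nonlinear Landau damping of wave envelopes in a quantum plasma, arXiv:1604.08751.
\bibitem{DHSZ} W.-P. D\"ull, A. Hermann, G. Schneider and D. Zimmermann, Justification of the 2D NLS equation for a fourth order nonlinear wave equation -- quadratic resonances do not matter much in case of analytic initial conditions, J. Math. Anal. Appl. 436 (2016), 847--867.
\bibitem{DSW} W.-P. D\"ull, G. Schneider and C. E. Wayne, Justification of the nonlinear Schr\"odinger equation for the evolution of gravity driven 2D surface water waves in a canal of finite depth, Arch. Ration. Mech. Anal. 220 (2016), 543--602.
\bibitem{GLPS} F. Golse, P.-L. Lions, B. Perthame and R. Sentis, Regularity of the moments of the solution of a transport equation, J. Funct. Anal. 76 (1988), 110--125.
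\bibitem{GOM} R. W. Gould, T. M. O'Neil and J. H. Malmberg, Plasma wave echo, Phys. Rev. Lett. 19 (1967), 219--222.
\bibitem{HK} D. Han-Kwan, From Vlasov-Poisson to Korteweg-de Vries and Zakharov-Kuznetsov, Comm. Math. Phys. 324 (2013), 961--993.
\bibitem{HMRW} D. D. Holm, J. E. Marsden, T. Ratiu and A. Weinstein, Nonlinear stability of fluid and plasma equilibria, Phys. Rep. 123 (1985), 1--116.
\bibitem{IT} Y. H. Ichikawa and T. Taniuti, Nonlinear wave modulation with account of the nonlinear Landau damping, J. Phys. Soc. Japan 34 (1973), 513--521.
\bibitem{K} L. A. Kalyakin, Asymptotic decay of a one-dimensional wave packet in a nonlinear dispersive medium, Math. USSR Sb. 60 (1988), 457--483.
\bibitem{KSM} P. Kirrmann, G. Schneider and A. Mielke, The validity of modulation equations for extended systems with cubic nonlinearities, Proc. Roy. Soc. Edinburgh Sect. A 122 (1992), 85--91.
\bibitem{LLP} H. Liu, Y. Lu and X. Pu, The bidirectional NLS approximation for the one-dimensional Euler-Poisson system, arXiv:2509.07371.
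\bibitem{LP} H. Liu and X. Pu, Justification of the NLS approximation for the Euler-Poisson equation, Comm. Math. Phys. 371 (2019), 357--398; arXiv:1801.07601.
\bibitem{LP2} H. Liu and X. Pu, Modulation approximation for the non-isentropic Euler-Poisson system, arXiv:2512.07071.
\bibitem{N} T. T. Nguyen, Landau damping and survival threshold, arXiv:2305.08672.
\bibitem{S} G. Schneider, Approximation of the Korteweg-de Vries equation by the nonlinear Schr\"odinger equation, J. Differential Equations 147 (1998), 333--354.
\bibitem{SI} K. Shimizu and Y. H. Ichikawa, Automodulation of ion oscillation modes in plasma, J. Phys. Soc. Japan 33 (1972), 789--792.
\bibitem{TW} N. Totz and S. Wu, A rigorous justification of the modulation approximation to the 2D full water wave problem, Comm. Math. Phys. 310 (2012), 817--883.
\bibitem{Z} V. E. Zakharov, Benney equations and quasiclassical approximation in the method of the inverse problem, Funct. Anal. Appl. 14 (1980), 89--98.
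\end{thebibliography}
\end{document}
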